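\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmMain}{Theorem \ref{Main}}
\newtheorem*{thmNasu}{Theorem \ref{Nasu}}
\newtheorem*{thmSofic}{Theorem \ref{Sofic}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\seq}[1]{\langle #1\rangle}

\begin{document}

\title{Shadowing is shared by commuting expansive maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nasu asked whether an expansive automorphism of an irreducible shift of finite type must have shadowing, that is, whether it must itself be conjugate to a shift of finite type. We prove that it must.

More generally, let $f$ be a nonwandering expansive homeomorphism with shadowing on a compact metric space of any dimension. We show that every expansive surjection commuting with $f$, invertible or not, has shadowing. We also show that if $f$ is a transitive expansive factor of a shift of finite type, then every expansive homeomorphism commuting with $f$ is a factor of a shift of finite type. In particular, expansive automorphisms of irreducible sofic shifts are sofic.
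\end{abstract}

\maketitle

\section{Introduction}

A shift of finite type is a space of symbol sequences cut out by finitely many local rules. Such shifts are the standard models of hyperbolic dynamics: by Bowen's theorem \cite{bowen}, each basic set of an Axiom A diffeomorphism is a factor of one. Once a system is known to be of finite type, its entropy, its periodic orbits and its measure of maximal entropy can all be read from a single matrix.

The dynamical property behind these models is shadowing, which asks that every approximate orbit stay close to a true one. Walters \cite{walters} proves that the shift spaces with shadowing are exactly those of finite type. Good and Meddaugh \cite{good-meddaugh} extend this to all compact totally disconnected systems: those with shadowing are the inverse limits of shifts of finite type under bonding maps satisfying the Mittag-Leffler condition (a condition which cannot be omitted \cite{peng}). These theorems identify shadowing with finite type structure. They leave open the problem of showing that a given system has either.

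A long-standing instance of this problem is a question of Nasu \cite{nasu-textile}, which forms Section 12 of Boyle's list of open problems in symbolic dynamics \cite{boyle-open}. \emph{Is an expansive automorphism of an irreducible shift of finite type conjugate to a shift of finite type?} For full shifts, this asks whether every expansive reversible cellular automaton has shadowing. Boyle and Lind \cite{boyle-lind} show that finite type passes between directions in the same expansive component of a $\Z^d$-action, so the difficulty is to cross the nonexpansive directions. The analogous statement for positively expansive cellular automata is due to Nasu \cite{nasu-textile} and K\r{u}rka \cite{kurka}. Nasu \cite{nasu-onesided} settles the case of one-sided full shifts, as conjectured by Boyle and Maass \cite{boyle-maass}, and in \cite{nasu-resolving} the case in which the automorphism or its inverse has no memory or no anticipation. Jalonen and Kari \cite{jalonen-kari} deduce shadowing for expansive cellular automata from a one-sided form of shadowing. Boyle \cite{boyle-sofic} shows that the automorphism cannot be a strictly sofic almost Markov shift, and records an example of D.~Fiebig in which a reducible shift gives a negative answer. As far as we know, the question has remained open even for full shifts.

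\medskip

We show that the answer is yes. Neither invertibility of the commuting map nor total disconnectedness of the space is needed. Here a surjection is called expansive if any two distinct bi-infinite orbits are, at some time, a definite distance apart.

\begin{thmMain}
Let $f$ be a nonwandering expansive homeomorphism with shadowing on a compact metric space. Then every expansive surjection commuting with $f$ has shadowing.
\end{thmMain}

\begin{thmNasu}
Let $g$ be an expansive surjective endomorphism of a nonwandering shift of finite type. Then the natural extension of $g$ is conjugate to a shift of finite type. In particular, an expansive automorphism of an irreducible shift of finite type is conjugate to a shift of finite type.
\end{thmNasu}

The method also applies to factors of shifts of finite type, which usually do not have shadowing.

\begin{thmSofic}
Let $f$ be a transitive expansive homeomorphism which is a factor of a shift of finite type. Then every expansive homeomorphism commuting with $f$ is a factor of a shift of finite type. In particular, an expansive automorphism of an irreducible sofic shift is conjugate to a sofic shift.
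\end{thmSofic}

Although the statements are topological, the main step is an entropy argument. For a cellular automaton it runs as follows. Start from a random configuration and, about once in every $n$ steps, at a random moment, replace everything far to the left of the origin by fresh random symbols. A column of the space-time diagram very far to the right looks locally like a column of an undisturbed orbit, so information reaches it from the left at no more than the usual rate. By expansivity, that column determines the column at the origin. There each replacement costs a bounded amount of information. But if a replacement can produce a word which no orbit produces, then it sometimes reveals the moment at which it happened, and this is worth a multiple of $\log n$. For large $n$ we have a contradiction. Thus errors on one side can always be shadowed, and a geometric iteration reduces arbitrary errors to errors of this kind.

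Several ingredients have precedents. One-sided expansivity and one-sided shadowing are studied for cellular automata in \cite{jalonen-kari}, building on Nasu's work, and the reduction in Section \ref{Commuting} is a counterpart of the result of \cite{jalonen-kari} mentioned above. Playing the entropy of rare random modifications against their bounded cost is familiar from the Lanford--Ruelle theorem \cite{lanford-ruelle}. The rate we use is an entropy along stable sets in the spirit of \cite{ledrappier-young}, written as a rate distortion function as in \cite{lindenstrauss-tsukamoto}.

\medskip

Section \ref{Prelim} collects definitions and the standard results we use. Section \ref{Stable} contains the entropy argument (Theorem \ref{Key}). In Section \ref{Commuting} we pass to arbitrary errors and prove Theorem \ref{Main}. Section \ref{TotDisc} answers Nasu's question, and Section \ref{Factors} treats sofic shifts and other factors.

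\section{Preliminaries and Definitions}\label{Prelim}

All phase spaces are compact and metric, maps between them are continuous, and shift spaces are two-sided. A system is \emph{nonwandering} if all of its points are, and \emph{transitive} if it has a dense forward orbit. We refer to \cite{lind-marcus} for symbolic dynamics.

\begin{dfn}
Let $g:X\to X$ be a surjection. A \emph{$\delta$-pseudo-orbit} is a sequence $\seq{x_t}$, indexed by an interval of $\Z$, with $d(gx_t,x_{t+1})\le\delta$ throughout. An \emph{orbit} is a $0$-pseudo-orbit indexed by $\Z$. An orbit $z$ \emph{$\epsilon$-shadows} $\seq{x_t}$ if $d(z_t,x_t)\le\epsilon$ wherever $x_t$ is defined. The map $g$ has \emph{shadowing} if to each $\epsilon>0$ there corresponds $\delta>0$ for which all $\delta$-pseudo-orbits are $\epsilon$-shadowed. It is \emph{expansive}, with constant $c>0$, if no orbit $c$-shadows a different orbit.
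\end{dfn}

Since $g$ is onto, every finite piece of an orbit extends to an orbit. The orbits form a compact subspace of $X^\Z$, and the shift on this space is the \emph{natural extension} of $g$. The \emph{splice} $x*y$ of two orbits is the sequence equal to $x_t$ for $t<0$ and to $y_t$ for $t\ge0$.

We will always have a homeomorphism $f$ and a surjection $g$ which commute. \emph{Orbits and pseudo-orbits refer to $g$, whereas stable and unstable sets refer to $f$.} Thus
\begin{align*}
W^s_\epsilon(x)&=\{y: d(f^ix,f^iy)\le\epsilon\text{ for all }i\ge0\},\\
W^u_\epsilon(x)&=\{y: d(f^ix,f^iy)\le\epsilon\text{ for all }i\le0\}.
\end{align*}
If $g$ takes $\eta$-close points to $\epsilon$-close points, then $gW^s_\eta(x)\subseteq W^s_\epsilon(gx)$, and likewise for $W^u$. The same is true of factor maps.

Artigue \cite{artigue}, refining a theorem of Fathi \cite{fathi}, shows that for any expansive homeomorphism $f$ there are a compatible metric and constants $r>0$ and $\lambda>1$ such that
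\begin{equation}\label{selfsim}
\max\{d(fx,fy),d(f^{-1}x,f^{-1}y)\}=\lambda d(x,y)\quad\text{whenever }d(x,y)\le r.
\end{equation}
We always use such a metric. Put $r_1=r/(4\lambda)$, and call $(a,b;a',b')$ a \emph{quadrilateral} if
\[b\in W^u_{r_1}(a),\quad b'\in W^u_{r_1}(a'),\quad a'\in W^s_{r_1}(a),\quad b'\in W^s_{r_1}(b).\]

\begin{lemma}\label{Metric}
Let $f$ be an expansive homeomorphism.
\begin{enumerate}
\item If $y\in W^s_r(x)$, then $d(f^ix,f^iy)=\lambda^{-i}d(x,y)$ for all $i\ge-1$. Hence, for $\epsilon\le r$, the set $W^s_\epsilon(x)$ consists of the points of $W^s_r(x)$ within $\epsilon$ of $x$, and $fW^s_\epsilon(x)=W^s_{\epsilon/\lambda}(fx)$. The same holds for $W^u$ and $f^{-1}$, and $W^s_r(x)\cap W^u_r(x)=\{x\}$.
\item If $(a,b;a',b')$ is a quadrilateral, then $d(a',b')\le2d(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $y\ne x$ and $d_i=d(f^ix,f^iy)$. If $d_{i+1}=\lambda d_i$ for some $i\ge0$, then \eqref{selfsim} gives $d_{i+2}=\lambda d_{i+1}$ and so on, which is impossible as these distances are at most $r$. So $d_{i-1}=\lambda d_i$ for all $i\ge0$, and the other assertions follow.

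For (2), suppose that $d(a',b')>2d(a,b)$, and choose $n\ge0$ with $r/\lambda<\lambda^nd(a',b')\le r$. By (1), $f^n$ multiplies both $d(a,b)$ and $d(a',b')$ by $\lambda^n$. Hence $\lambda^nd(a',b')\le\lambda^nd(a,b)+2r_1$, and so $\lambda^nd(a',b')<4r_1=r/\lambda$, a contradiction.
\end{proof}

\begin{dfn}
Let the surjection $g$ commute with the expansive homeomorphism $f$. We say that $g$ is \emph{left expansive}, with constant $c\in(0,r]$, if $y_0\in W^u_r(x_0)$ whenever an orbit $y$ $c$-shadows an orbit $x$. It is \emph{right expansive} if this holds with $W^s_r$ in place of $W^u_r$.
\end{dfn}

An expansive map has both properties. When $f$ is a shift, they say that a sufficiently wide column of the space-time diagram of $g$ determines everything to its left, or to its right.

A \emph{Smale space} $(f,X)$ is an expansive homeomorphism with shadowing; this agrees with Ruelle's definition \cite{ombach,ruelle}. In that case $(f^{-1},X)$ is also a Smale space. If $x$ and $y$ are close enough, then $W^s_{r/2}(x)\cap W^u_{r/2}(y)$ is a single point $[x,y]$, whose distance from $x$ tends uniformly to $0$ with $d(x,y)$.

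We use the following classical facts \cite{aoki-hiraide,killough-putnam,ruelle,ruelle-sullivan}. A nonwandering Smale space is a finite disjoint union of clopen transitive pieces, each with a unique measure of maximal entropy. The average $\mu$ of these measures has full support and is locally a product. Precisely, there is $\delta_0>0$ such that each closed $\delta_0$-ball lies in an open set $O$ which the bracket identifies with a product $A\times B$, the sets $\{a\}\times B$ being the sets $O\cap W^s_r(z)$ for $z\in O$, and $\mu|_O$ is a product measure.

\begin{lemma}\label{Measure}
Let $(f,X)$ be a nonwandering Smale space.
\begin{enumerate}
\item Every surjection $g$ commuting with $f$ preserves $\mu$.
\item Let $0<\delta\le\delta_0$ and $y\in W^s_\delta(x)$, and let the Borel set $V'$ contain almost every point of some neighbourhood of $y$. Then $W^s_{2\delta}(z)$ meets $V'$ for almost every $z$ in some neighbourhood of $x$.
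\end{enumerate}
\end{lemma}

\begin{proof}
The image under $g$ of a transitive piece is transitive, so it lies in a single piece. As $g$ is onto, it permutes the pieces and maps each onto the next. Factor maps do not increase entropy, so $f$ has the same entropy on a piece $X'$ as on $gX'$. The measure of maximal entropy of $gX'$ lifts to an $f$-invariant measure on $X'$ of no smaller entropy, which must be the measure of maximal entropy of $X'$. This proves (1).

For (2), write $x=(a,b)$ and $y=(a,b')$ in product coordinates. By Fubini's theorem and full support, for almost every $a_1$ near $a$ there are points $b_2$ arbitrarily near $b'$ with $(a_1,b_2)\in V'$. If $z=(a_1,b_1)$ is close enough to $x$, then some such point lies in $W^s_r(z)$ and within $2\delta$ of $z$.
\end{proof}

Finally, we recall some information theory \cite{gray}. Random variables take values in standard Borel spaces, and $Q$ takes finitely many values. The conditional mutual information is $I(Q;A\mid B)=H(Q\mid B)-H(Q\mid A,B)\ge0$. It does not increase when $Q$ is replaced by a function of $Q$. If $B$ is a function of $V$, and $A$ and $V$ are conditionally independent given $B$, then the chain rule gives
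\begin{equation}\label{info}
I(Q;A\mid V)=I(Q,V;A\mid B)\ge I(Q;A\mid B).
\end{equation}
In particular, if $V,A_1,\dots,A_K$ are independent, then
\begin{equation}\label{indep}
I(Q;A_1,\dots,A_K\mid V)\ge\sum_j I(Q;A_j).
\end{equation}

\section{Shadowing along Stable Sets}\label{Stable}

Call $\seq{u_t}$ a \emph{stable $\gamma$-pseudo-orbit} if $u_{t+1}\in W^s_\gamma(gu_t)$ throughout. When $\gamma\le r$, its image under $f^i$, $i\ge0$, is a stable $\lambda^{-i}\gamma$-pseudo-orbit. So applying $f$ makes the errors as small as we please. The next lemma says that, for a left expansive map, the original pseudo-orbit can still be recovered approximately from the image, with an accuracy that does not depend on $i$.

\begin{lemma}\label{Recover}
Let $g$ be left expansive with constant $c$, and let $0<\alpha\le c$. There are $\gamma\in(0,\alpha]$ and integers $N,k\ge1$ with the following property. If $\seq{u_t}$ and $\seq{v_t}$ are stable $\gamma$-pseudo-orbits indexed by $0\le t<T$, if $i\ge k$, and if $d(f^iu_t,f^iv_t)\le c$ for all these $t$, then
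\[d(f^ju_t,f^jv_t)\le\alpha\quad\text{for }0\le j\le i-k\text{ and }iN\le t<T-iN.\]
\end{lemma}

\begin{proof}
Let $\eta=(1-\lambda^{-1})\alpha/2$. There are $\gamma\le\alpha$ and $N$ such that any two $\gamma$-pseudo-orbits $x,y$ which are $c$-close on $[-N,N]$ satisfy
\[d(f^{-1}x_0,f^{-1}y_0)\le\lambda^{-1}d(x_0,y_0)+\eta.\]
Otherwise a limit of counterexamples would be a pair of $c$-close orbits contradicting left expansivity and Lemma \ref{Metric}(1).

Put $b_m=\alpha/2+\lambda^{-m}(c-\alpha/2)$, so that $b_0=c$ and $b_{m+1}=\lambda^{-1}b_m+\eta\le c$. By induction on $m\le i$, we have $d(f^{i-m}u_t,f^{i-m}v_t)\le b_m$ for $mN\le t<T-mN$. Choose $k$ with $b_k\le\alpha$.
\end{proof}

Suppose that $(f,X)$ is a Smale space and that $g$ is a commuting surjection. By a \emph{factor of $(f,g,X)$} we mean a surjection $\pi:X\to Y$ which carries $f$ to an expansive homeomorphism of $Y$ and $g$ to a map of $Y$. These maps of $Y$ are again written $f$ and $g$. Until Section \ref{Factors}, only the case in which $\pi$ is the identity is needed.

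\begin{theorem}\label{Key}
Let $(f,X)$ be a nonwandering Smale space, $g$ a commuting surjection, and $\pi:X\to Y$ a factor of $(f,g,X)$ such that $g$ is left expansive on $Y$. For each $\epsilon>0$ there is $\delta>0$ such that, if $x$ and $y$ are orbits in $X$ with $y_0\in W^s_\delta(x_0)$, then some orbit $z$ in $Y$ satisfies
\[z_t\in W^s_\epsilon\big(\pi(x*y)_t\big)\quad\text{for all }t\in\Z.\]
\end{theorem}

\begin{proof}
The constants $r$, $\lambda$ and $c$ below are those of $Y$. Choose $\alpha>0$ such that $3\alpha\le\epsilon$, $4\alpha\le c$, and $g$ takes $4\alpha$-close points of $Y$ to $r/2$-close points. Take $\gamma$, $N$ and $k$ from Lemma \ref{Recover}, and note that $2\gamma\le r/2$. Choose $\delta\le\delta_0$ such that $\pi$ takes $4\delta$-close points to $\gamma$-close points. The measure $\nu=\pi_*\mu$ is invariant under both $f$ and $g$, by Lemma \ref{Measure}.

Suppose that the conclusion fails for some $x$ and $y$, and put $w=\pi(x*y)$. Write $d_M(u,v)=\max_{0\le j\le M}d(f^ju,f^jv)$. By compactness there is $M\ge1$ such that
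\begin{equation}\label{forbidden}
\text{no orbit $z$ has $d_M(z_t,w_t)\le\epsilon$ for all $|t|\le M$.}
\end{equation}

\smallskip
\emph{Step 1: resampling along stable sets.}
Let $D$ be the closed $2\delta$-ball about $x_0$. Choose a finite Borel partition $\mathcal P$ of $Y$ into sets of diameter at most $\gamma$, one of which is $\pi(D)$. Call $u$ and $v$ equivalent if they lie in the same member of $\mathcal P$ and $v\in W^s_r(u)$. In that case $v\in W^s_\gamma(u)$, so this is an equivalence relation. The same formula defines a closed equivalence relation on the closure of each member. Hence there is a Borel function $\xi$ from $Y$ to a compact metric space whose fibres are the equivalence classes. Let $\nu_\zeta$ be the conditional measure of $\nu$ on the fibre $\xi^{-1}(\zeta)$. To \emph{resample} a point $u$ is to replace it by a random point with law $\nu_{\xi(u)}$. Resampling preserves $\nu$.

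Let $Z$ have law $\nu$, and let $Z'$ be obtained by resampling $g^MZ$. Let $\theta$ be the probability that
\begin{equation}\label{event}
\begin{aligned}
d_M(g^{M+t}Z,w_t)&\le\alpha\quad\text{for }-M\le t<0,\\
d_M(g^tZ',w_t)&\le\alpha\quad\text{for }0\le t\le M.
\end{aligned}
\end{equation}
We claim that $\theta>0$. Let $V$ be an open neighbourhood of $w_0=\pi y_0$ such that the second line of \eqref{event} holds when $Z'\in V$. The set $G=\{u:\nu_{\xi(u)}(V)>0\}$ is a union of equivalence classes, and $\nu(V\setminus G)=0$. Apply Lemma \ref{Measure}(2) with $V'=D\cap\pi^{-1}(V\cap G)$. For almost every $p$ near $x_0$, it gives a point of $V'$ whose image is equivalent to $\pi p$, so that $\pi p\in G$. Since $g$ preserves $\mu$, it follows that $g^M\pi p\in G$ for almost every $p$ in some neighbourhood $U$ of $x_{-M}$. If $U$ is small, then the first line of \eqref{event} holds when $Z\in\pi(U)$. As $\mu(U)>0$, the claim follows.

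\smallskip
\emph{Step 2: a random pseudo-orbit and its description.}
A \emph{description of length $\ell\ge1$} is a pair of random variables $(Z,R)$ in which $Z$ has law $\nu$, the sequence $R=\seq{R_t}_{0\le t<\ell}$ takes finitely many values in $Y^\ell$, and almost surely $d(R_t,g^tZ)\le\alpha$ for all $0\le t<\ell$. Descriptions of every length exist, by compactness. Put $h=\log|\mathcal P|$ and
\begin{equation}\label{rate}
\rho=\inf\frac{I(R;Z\mid\xi(Z))+h}{\ell},
\end{equation}
the infimum being over all descriptions of all lengths.

We now make three choices, in this order. Choose an integer $n\ge2M+1$ with
\begin{equation}\label{choicen}
\theta\log\frac{n}{2M+1}>h+1.
\end{equation}
Choose a description $(Z,R)$, of length $L$ say, with
\begin{equation}\label{choiceL}
I(R;Z\mid\xi(Z))+h\le L\Big(\rho+\frac1{3n}\Big).
\end{equation}
Choose $i\ge M+k$ so large that every $\lambda^{-i}\gamma$-pseudo-orbit $\seq{u_t}_{0\le t<L}$ has $d(u_t,g^tu_0)\le\alpha$ throughout.

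Let $K$ be a large multiple of $L$ and put $T=3nK$. Divide the time interval $[0,T)$ into $K$ consecutive \emph{blocks} of length $3n$. For $1\le j\le K$, let $\tau_j$ be uniformly distributed on the $n$ integers in the middle third of the $j$th block. Let $S_0$ have law $\nu$, let $S_0,\tau_1,\dots,\tau_K$ be independent, and write $\tau=\seq{\tau_j}$. For $0<t<T$, let $S_t=gS_{t-1}$ unless $t$ is one of the $\tau_j$, in which case $S_t$ is obtained by resampling $gS_{t-1}$. Then $S=\seq{S_t}$ is almost surely a stable $\gamma$-pseudo-orbit, and each $S_t$ has law $\nu$, even conditionally on $\tau$.

For $0\le l<T/L$ put $Z_l=f^iS_{lL}$. Given $(\tau,S)$, choose random sequences $Q_l\in Y^L$ independently, $Q_l$ having the conditional law of $R$ given $Z=Z_l$. Thus $(Z_l,Q_l)$ has the same law as $(Z,R)$. Let $Q=\seq{Q(t)}_{0\le t<T}$ be the concatenation of the $Q_l$. It takes finitely many values, and by the choice of $i$, almost surely
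\begin{equation}\label{close}
d(Q(t),f^iS_t)\le2\alpha\quad\text{for }0\le t<T.
\end{equation}
We estimate $J=I(Q;\tau,S\mid S_0)$ in two ways.

\smallskip
\emph{Step 3: the upper bound.}
We claim that, off a null set, $\xi(Z_l)$ is determined by $S_0$, by $Q_0,\dots,Q_{l-1}$ and by the member of $\mathcal P$ containing $Z_l$. Take two outcomes which share these data, and let $\seq{u_t}$ and $\seq{u'_t}$ be the corresponding sequences $\seq{f^iS_t}$. Then $u'_0=u_0$. Suppose that $u'_t\in W^s_r(u_t)$ and $t<lL$. By \eqref{close} and Lemma \ref{Metric}(1), $u'_t\in W^s_{4\alpha}(u_t)$. So $gu'_t\in W^s_{r/2}(gu_t)$, and
\[u'_{t+1}\in W^s_{r/2+2\gamma}(u_{t+1})\subseteq W^s_r(u_{t+1}).\]
By induction $u'_{lL}\in W^s_r(u_{lL})$. These two points lie in the same member of $\mathcal P$, so they are equivalent, as claimed.

It follows that $H(Q_l\mid S_0,Q_0,\dots,Q_{l-1})\le h+H(Q_l\mid\xi(Z_l))$. Also $H(Q\mid\tau,S)=\sum_lH(Q_l\mid Z_l)$ by construction. Therefore, by \eqref{choiceL},
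\begin{equation}\label{upper}
J\le\sum_l\big(h+I(Q_l;Z_l\mid\xi(Z_l))\big)\le T\Big(\rho+\frac1{3n}\Big)=K(3n\rho+1).
\end{equation}

\smallskip
\emph{Step 4: the lower bound.}
For each value of $Q$ of positive probability, select one stable $\gamma$-pseudo-orbit $\hat S$ which satisfies \eqref{close} in place of $S$. Then $\hat S$ is a function of $Q$, and $d(f^i\hat S_t,f^iS_t)\le4\alpha\le c$ for all $t$. By Lemma \ref{Recover}, almost surely
\begin{equation}\label{decoded}
d_M(\hat S_t,S_t)\le\alpha\quad\text{for }iN\le t<T-iN.
\end{equation}
Call $j<K$ \emph{good} if the $j$th and $(j+1)$st blocks lie in $[iN,T-iN)$. At least $K-b$ indices are good, where $b$ does not depend on $K$.

Write $V_j=(S_0,S_{\tau_1},\dots,S_{\tau_{j-1}})$. Since $\tau$ and $V_{K+1}$ determine $S$, the chain rule and \eqref{indep} give
\begin{equation}\label{chain}
J\ge\sum_{j=1}^K I(Q;\tau_j)+\sum_{j=1}^K I(Q;S_{\tau_j}\mid\tau,V_j).
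\end{equation}
All terms are nonnegative. Let $j$ be good.

For the first sum, call a time $s$ in the middle third of the $j$th block an \emph{alarm} if $d_M(\hat S_{s+t},w_t)\le2\alpha$ for all $|t|\le M$. The set of alarms is a function of $Q$. If $s$ is an alarm, then $d_M(S_{s+t},w_t)\le3\alpha\le\epsilon$ for $|t|\le M$, by \eqref{decoded}. By \eqref{forbidden}, $S$ is not a piece of an orbit on $[s-M,s+M]$, so $|\tau_j-s|\le M$. On the other hand, $(S_{\tau_j-M},S_{\tau_j})$ has the law of the pair $(Z,Z')$ of Step 1. So by \eqref{event} and \eqref{decoded}, $\tau_j$ is itself an alarm with probability at least $\theta$. Hence $H(\tau_j\mid Q)\le\theta\log(2M+1)+(1-\theta)\log n$, that is,
\begin{equation}\label{gain}
I(Q;\tau_j)\ge\theta\log\frac n{2M+1}.
\end{equation}

For the second sum, condition on a value of $\tau$. By the definition of resampling, $\xi(S_{\tau_j})$ is a function of $V_j$, and $S_{\tau_j}$ and $V_j$ are conditionally independent given $\xi(S_{\tau_j})$. Moreover, $S$ follows an orbit on $[\tau_j,\tau_{j+1})$. So by \eqref{decoded}, $S_{\tau_j}$ and the restriction of $\hat S$ to this interval form a description of length $\tau_{j+1}-\tau_j$. By \eqref{info} and \eqref{rate}, for this value of $\tau$,
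\[I(Q;S_{\tau_j}\mid V_j)\ge I(Q;S_{\tau_j}\mid\xi(S_{\tau_j}))\ge(\tau_{j+1}-\tau_j)\rho-h.\]
The mean of $\tau_{j+1}-\tau_j$ is $3n$, so averaging over $\tau$ gives
\begin{equation}\label{cost}
I(Q;S_{\tau_j}\mid\tau,V_j)\ge3n\rho-h.
\end{equation}

Combining \eqref{upper}, \eqref{chain}, \eqref{gain} and \eqref{cost}, we obtain
\[(K-b)\Big(3n\rho-h+\theta\log\frac n{2M+1}\Big)\le K(3n\rho+1).\]
Dividing by $K$ and letting $K\to\infty$ contradicts \eqref{choicen}.
\end{proof}

\section{Shadowing for Commuting Maps}\label{Commuting}

Throughout this section, $(f,X)$ is a nonwandering Smale space and $g$ is a commuting surjection. A small error has a stable part and an unstable part. Theorem \ref{Key}, for $f$ or for $f^{-1}$, deals with either part alone, but the correction of one part need not survive the presence of the other. We will remove the unstable part by successive approximation. For this we need a quantitative form of the theorem.

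\begin{lemma}\label{Lipschitz}
Let $g$ be right expansive. There are $\delta_1>0$, $C\ge1$ and numbers $\kappa_t\in(0,C]$, $t\in\Z$, with $\kappa_t\to0$ as $t\to+\infty$, such that the following holds. If $0<a\le\delta_1$ and $x,y$ are orbits with $y_0\in W^u_a(x_0)$, then there is an orbit $z$ with $z_t\in W^u_{\kappa_ta}((x*y)_t)$ for all $t$.
\end{lemma}

\begin{proof}
Let $c$ be the constant of right expansivity. Let $\delta_1\le c$ be given by Theorem \ref{Key} for $f^{-1}$, with $\pi$ the identity and $\epsilon=c$.

There are numbers $\omega_t\in(0,c]$, $t\ge0$, tending to $0$, such that $d(u_t,v_t)\le\omega_t$ whenever $u,v$ are orbits with $v_s\in W^u_c(u_s)$ for all $s\ge0$. If not, then shifting time and taking a limit would give orbits with $u_0\ne v_0$ and $v_s\in W^u_c(u_s)$ for all $s\in\Z$. Right expansivity would give $v_0\in W^s_r(u_0)$ as well, contradicting Lemma \ref{Metric}(1). Put $\omega_t=c$ for $t<0$.

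Given $a$, $x$ and $y$, choose $n\ge0$ with $\delta_1/\lambda<\lambda^na\le\delta_1$. Then $f^ny_0\in W^u_{\delta_1}(f^nx_0)$, so there is an orbit $z'$ with $z'_t\in W^u_c(f^n(x*y)_t)$ for all $t$. By the last paragraph, $c$ may be replaced here by $\omega_t$. The orbit $z=f^{-n}z'$ then has $z_t\in W^u_{\lambda^{-n}\omega_t}((x*y)_t)$. As $\lambda^{-n}<\lambda a/\delta_1$, we may take $\kappa_t=\lambda\omega_t/\delta_1$ and $C=\lambda c/\delta_1$.
\end{proof}

\begin{lemma}\label{Straighten}
Let $g$ be right expansive. For each $\epsilon>0$ there is $\delta>0$ such that, if $x,y$ are orbits with $d(x_0,y_0)\le\delta$, then there are orbits $\bar x,\bar y$ with $\bar y_0\in W^s_\epsilon(\bar x_0)$ and
\[d(\bar x_t,x_t)\le\epsilon\text{ for }t\le0,\qquad d(\bar y_t,y_t)\le\epsilon\text{ for }t\ge0.\]
\end{lemma}

\begin{proof}
For orbits with $x_0$ close to $y_0$, put $a(x,y)=d(x_0,[y_0,x_0])$; this is the unstable part of the error. We first show that, if $\beta>0$ is small enough and $d(x_0,y_0)\le\beta$, then there are orbits $x',y'$ such that, with $a=a(x,y)$,
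\begin{equation}\label{step}
\begin{gathered}
a(x',y')\le a/2,\\
d(x'_t,x_t)\le3Ca\text{ for }t\le0,\qquad d(y'_t,y_t)\le3Ca\text{ for }t\ge0.
\end{gathered}
\end{equation}
We may assume that $a>0$. Fix $m\ge1$, independently of $\beta$, with $8C\kappa_m\le1$. The distances from $x_0$ of the points $p$, $x'_0$, $q$, $y'_0$ and $p'$ constructed below tend uniformly to $0$ with $\beta$. So for small $\beta$ the brackets we use are defined, Lemma \ref{Lipschitz} applies, and, by uniform continuity of $g,\dots,g^m$, the sides of each quadrilateral named below have the required size.

Let $p=[y_0,x_0]$, so that $p\in W^u_a(x_0)$. Apply Lemma \ref{Lipschitz} to $x$ and an orbit through $p$. This gives an orbit $x'$ with $d(x'_t,x_t)\le(C+1)a$ for $t\le0$, and $x'_t\in W^u_{\kappa_ta}(g^tp)$ for $t\ge0$. Let $q=[x'_0,y_0]$. For $0\le t\le m$, the points $(g^tp,x'_t;y_t,g^tq)$ form a quadrilateral. By Lemma \ref{Metric},
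\begin{equation}\label{transfer}
y_t\in W^u_{2\kappa_ta}(g^tq)\quad\text{for }0\le t\le m.
\end{equation}
Now apply Lemma \ref{Lipschitz} to an orbit which is at $q$ at time $0$ and the orbit $y$, spliced at time $m$. Since $2C\kappa_ma\le a/4$, we obtain an orbit $y'$ with
\[y'_t\in W^u_{a/4}(g^tq)\text{ for }0\le t<m,\qquad y'_t\in W^u_{a/4}(y_t)\text{ for }t\ge m.\]
Together with \eqref{transfer}, this gives $d(y'_t,y_t)\le3Ca$ for all $t\ge0$. Finally, let $p'=[y'_0,x'_0]$. Then $(q,y'_0;x'_0,p')$ is a quadrilateral, so $a(x',y')=d(x'_0,p')\le2d(q,y'_0)\le a/2$. This proves \eqref{step}.

Decrease $\beta$ so that $[v,u]\in W^s_\epsilon(v)$ whenever $d(u,v)\le\beta$. Choose $\delta$ so that $d(x_0,y_0)\le\delta$ implies $6Ca(x,y)\le\epsilon$ and $\delta+12Ca(x,y)\le\beta$. Starting from such a pair, \eqref{step} can be applied indefinitely, since the past of $x$ and the future of $y$ each move by at most $6Ca(x,y)$ in total. Let $(\bar x,\bar y)$ be a limit point of the resulting pairs $(x^{(n)},y^{(n)})$. The distance from $x^{(n)}_0$ to $W^s_\epsilon(y^{(n)}_0)$ tends to $0$, so $\bar x_0\in W^s_\epsilon(\bar y_0)$, as required.
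\end{proof}

\begin{theorem}\label{Splice}
Let $\pi:X\to Y$ be a factor of $(f,g,X)$. Suppose that $g$ is right expansive on $X$ and left expansive on $Y$. For each $\epsilon>0$ there is $\delta>0$ such that, if $x,y$ are orbits in $X$ with $d(x_0,y_0)\le\delta$, then $\pi(x*y)$ is $\epsilon$-shadowed by an orbit in $Y$.
\end{theorem}

\begin{proof}
Let $\eta$ be the number given by Theorem \ref{Key} for $\epsilon/2$, decreased so that $\pi$ takes $\eta$-close points to $\epsilon/2$-close points. Take $\delta$ from Lemma \ref{Straighten} for $\eta$. Then $\pi(\bar x*\bar y)$ is within $\epsilon/2$ of $\pi(x*y)$ at all times, and it is $\epsilon/2$-shadowed.
\end{proof}

It remains to pass from one error to many, which is a standard use of expansivity.

\begin{theorem}\label{Main}
Let $f$ be a nonwandering expansive homeomorphism with shadowing on a compact metric space. Then every expansive surjection commuting with $f$ has shadowing.
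\end{theorem}

\begin{proof}
Let $g$ be such a surjection, with expansivity constant $c$, and let $\epsilon>0$. By Theorem \ref{Splice} with $\pi$ the identity, there is $\eta\le\min\{\epsilon,c/2\}$ such that $x*y$ is $c/2$-shadowed whenever $d(x_0,y_0)\le\eta$. By expansivity and compactness there are $N$ and $\delta>0$ such that two $\delta$-pseudo-orbits which are $c$-close on $[t-N,t+N]$ are $\eta$-close at time $t$. Decrease $\delta$ so that every $\delta$-pseudo-orbit $w$ has $d(g^jw_s,w_{s+j})\le c/2$ for $0\le j\le N+1$.

By compactness it is enough to shadow a $\delta$-pseudo-orbit $w$ indexed by $t\ge0$. Extend it to negative times without errors. We show by induction on $n\ge0$ that some orbit is $c$-close to $w$ on $(-\infty,n]$. This is clear for $n=0$. If $z$ is such an orbit for $n$, then $z$ is $\eta$-close to $w$ on $(-\infty,s]$, where $s=n-N$. Splice $z$ at time $s$ with an orbit through $w_s$, and let $z'$ be an orbit which $c/2$-shadows the result. Then $z'$ is $c$-close to $w$ on $(-\infty,n+1]$.

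A limit of these orbits is $c$-close to $w$ at all times, and hence $\eta$-close at all times.
\end{proof}

\begin{corollary}\label{Mixing}
If an expansive homeomorphism $g$ commutes with a nonwandering Smale space $(f,X)$, then $(g,X)$ is a nonwandering Smale space, and it is mixing if and only if $(f,X)$ is. In particular, if one element of a $\Z^d$-action is a nonwandering Smale space, then so is every expansive element.
\end{corollary}

\begin{proof}
The map $g$ has shadowing by Theorem \ref{Main}, and it is nonwandering because it preserves the fully supported measure $\mu$. The spectral decomposition \cite{aoki-hiraide} partitions $X$ into finitely many clopen sets, on each of which a power of $g$ is mixing. This partition is unique, so $f$ permutes its members. If $f$ is mixing there is only one member, and $g$ is mixing. The converse follows by symmetry.
\end{proof}

\begin{remark}
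Theorem \ref{Main} fails if $f$ is allowed to have wandering points, or if either map is not assumed to be expansive.
\end{remark}

\begin{proof}
The first example is Fiebig's \cite{boyle-sofic}. Let $f$ be the shift of finite type with allowed words $00$, $0a$, $0b$, $a1$, $b1$, $11$. Let $g$ fix the two constant sequences and act as $f$ on sequences containing $a$ and as $f^{-1}$ on those containing $b$. Reading the coordinate at $0$ conjugates $g$ to the shift space generated by $0^\infty a1^\infty$ and $1^\infty b0^\infty$. This contains $a1^n$ and $1^nb$ but not $a1^nb$, so it is not of finite type. For the other two assertions, the identity on the Cantor set has shadowing and commutes with everything, and the identity on the torus commutes with a hyperbolic automorphism but does not have shadowing.
\end{proof}

\section{Commuting maps of totally disconnected spaces}\label{TotDisc}

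We can now answer Nasu's question. An \emph{endomorphism} of a shift space is a map commuting with the shift, and an \emph{automorphism} is a bijective endomorphism. For a finite clopen partition $\mathcal U$, let $\mathcal O(\mathcal U)\subseteq\mathcal U^\Z$ be the shift space of itineraries of orbits of $g$. This is the two-sided version of the orbit space of \cite{good-meddaugh}.

\begin{theorem}\label{Nasu}
Let $g$ be an expansive surjective endomorphism of a nonwandering shift of finite type. Then the natural extension of $g$ is conjugate to a shift of finite type. In particular, an expansive automorphism of an irreducible shift of finite type is conjugate to a shift of finite type.
\end{theorem}

\begin{proof}
Let $\mathcal U$ be a clopen partition whose mesh is an expansivity constant for $g$. Taking itineraries conjugates the natural extension to $\mathcal O(\mathcal U)$. Let $\epsilon>0$ be smaller than the distance between any two members of $\mathcal U$. A shift of finite type is a Smale space, so Theorem \ref{Splice}, with $\pi$ the identity, supplies $\delta$. By expansivity there is $N$ such that orbits $x,y$ with the same itinerary on $[-N,N]$ have $d(x_0,y_0)\le\delta$. For such a pair, an orbit which $\epsilon$-shadows $x*y$ has the same itinerary as $x*y$. So whenever $uv$ and $vw$ are words of $\mathcal O(\mathcal U)$ and $v$ has length at least $2N+1$, $uvw$ is also a word. This characterizes shifts of finite type \cite[Theorem 2.1.8]{lind-marcus}.
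\end{proof}

Combining this with Corollary \ref{Mixing} and the standard theory of mixing shifts of finite type \cite{lind-marcus} gives the following.

\begin{corollary}
An expansive reversible one-dimensional cellular automaton is conjugate to a mixing shift of finite type. In particular, it is topologically mixing, it has a unique measure of maximal entropy, its zeta function is rational, and its entropy is the logarithm of a Perron number.
\end{corollary}

\section{Factors of shifts of finite type}\label{Factors}

An expansive homeomorphism which is a factor of a shift of finite type is called \emph{finitely presented} \cite{fried}. Examples include Smale spaces and pseudo-Anosov homeomorphisms, and the finitely presented shift spaces are the sofic shifts. We use two known results about such systems.

The first is a criterion of Fried \cite{fried}. Let $g$ be an expansive homeomorphism, and fix $\epsilon_0>0$ small compared with its expansivity constant. Write $[u,v]_g$ for the point, if there is one, which stays within $\epsilon_0$ of $u$ under all forward iterates of $g$ and within $\epsilon_0$ of $v$ under all backward iterates. A closed set $E$ is a \emph{rectangle} if $[u,v]_g$ exists and belongs to $E$ for all $u,v\in E$. \emph{If the space is a finite union of rectangles, then $g$ is finitely presented.}

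For the second, call a factor map $\pi:(f,X)\to(f,Y)$ a \emph{resolving extension} if $(f,X)$ is a transitive Smale space and $\pi$ is injective on each unstable set. \emph{Every transitive finitely presented system has a resolving extension $\pi$ which is minimal: each resolving extension has the form $\pi\circ\psi$ for some factor map $\psi$.} For an irreducible sofic shift, the minimal extension is the Fischer cover \cite{boyle-kitchens-marcus}. The general case is due to Fisher \cite{fisher}.

\begin{theorem}\label{Sofic}
Let $f$ be a transitive expansive homeomorphism which is a factor of a shift of finite type. Then every expansive homeomorphism commuting with $f$ is a factor of a shift of finite type. In particular, an expansive automorphism of an irreducible sofic shift is conjugate to a sofic shift.
\end{theorem}

\begin{proof}
Let $Y$ be the space, $g$ the commuting homeomorphism, and $\pi:X\to Y$ the minimal resolving extension of $(f,Y)$. Since $g\circ\pi$ is also a resolving extension, $g$ lifts to a surjection of $X$ commuting with $f$, which we again call $g$. Thus $\pi$ is a factor of $(f,g,X)$.

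We claim that the lift is right expansive. Let $x,y$ be $c$-close orbits in $X$, where $c$ is small. Then $\pi x=\pi y$, because $g$ is expansive on $Y$. Let $p=[x_0,y_0]$. The point $\pi p$ lies in small stable and unstable sets of $\pi x_0=\pi y_0$, so $\pi p=\pi y_0$ by Lemma \ref{Metric}(1). As $\pi$ is injective on the unstable set of $y_0$, we have $p=y_0$. Hence $y_0\in W^s_r(x_0)$, proving the claim.

Theorem \ref{Splice} therefore applies. Take $\delta$ from it for $\epsilon=\epsilon_0/2$, small enough that $\pi$ takes $\delta$-close points to $\epsilon_0/4$-close points and that the splices are in fact $\epsilon_0/4$-shadowed. Cover $X$ by finitely many closed sets of diameter at most $\delta$, and let $A$ be the image of one of them. For $u,v\in A$, splice the past of a lift of $v$ with the future of a lift of $u$. This shows that $[u,v]_g$ exists and stays within $\epsilon$ of $u$ in forward time and of $v$ in backward time. The set $E=\{[u,v]_g:u,v\in A\}$ is closed and contains $A$. It is a rectangle, because
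\[\big[[u,v]_g,[u',v']_g\big]_g=[u,v']_g.\]
Finitely many such sets cover $Y$, so $g$ is finitely presented by Fried's criterion. If $Y$ is totally disconnected, then the expansive homeomorphism $g$ is conjugate to a shift space, which is therefore sofic.
\end{proof}

Our last result shows that, for irreducible sofic shifts, the almost Markov hypothesis in Boyle's theorem \cite{boyle-sofic} is unnecessary.

\begin{corollary}
Let $f$ and $g$ be commuting expansive homeomorphisms, with $f$ transitive and finitely presented. Then $f$ has shadowing if and only if $g$ does. In particular, an irreducible sofic shift which commutes with a shift of finite type is of finite type.
\end{corollary}

\begin{proof}
Both maps preserve the fully supported measure $\pi_*\mu$, where $\pi$ is as in the last proof. So both are nonwandering, and Theorem \ref{Main} applies in either direction.
\end{proof}

Our arguments show that the commuting map is of finite type, but they do not say which shift of finite type it is. In particular, we do not know whether an expansive automorphism of a two-sided full shift must be shift equivalent to a full shift.

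\end{document}
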